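# Positivity of Kerov polynomials: the conjectures of Lassalle and of Goulden and Rattan

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Lassalle's conjecture (2008) that Jack characters, in their connected form, are polynomials with nonnegative integer coefficients in $\alpha$, $1-\alpha$ and the free cumulants of the Young diagram. We extend this positivity to Macdonald polynomials, where the free cumulants are replaced by the coefficients of Voiculescu's $S$-transform. We also prove the $C$-positivity conjecture of Goulden and Rattan (2005) for the characters of the symmetric groups.

## 1. Introduction

The operators at infinity of Nazarov and Sklyanin, and Cuenca's version for interpolation Macdonald functions [Cu], have eigenvalues that encode the shape of a Young diagram through Kerov's transition measure. The algebra generated by these eigenvalues also has a basis of characters. Kerov polynomials express the characters in terms of the shape. We settle two long-standing conjectures about their positivity.

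Throughout, $\mathbb N=\{0,1,2,\dots\}$, and $\operatorname{Res}_u$ is the coefficient of $u^{-1}$ in the expansion at $u=\infty$. For a rational function, this is the sum of the residues at its finite poles.

### 1.1. Lassalle's conjecture

Let $\alpha>0$ and $\beta=1-\alpha$. Let $J_\lambda(p_1,p_2,\dots)$ be the Jack function written in power sums, normalized so that $p_1^{|\lambda|}$ has coefficient $1$. The *Jack characters* $K_\mu(\lambda)$ are defined by
$$J_\lambda(1+p_1,p_2,p_3,\dots)=\sum_\mu K_\mu(\lambda)\,p_\mu/z_\mu ,$$
where $z_\mu=\prod_i i^{m_i(\mu)}m_i(\mu)!$. For $\alpha=1$ and $|\lambda|=n$, they are the normalized characters
$$n(n-1)\cdots(n-|\mu|+1)\,\chi^\lambda_{\mu\cup1^{n-|\mu|}}/\dim\lambda$$
of the symmetric group.

The connected characters $\widetilde K_\mu$ are defined by
$$-\log J_\lambda(1-\xi_1,-\xi_2,-\xi_3,\dots)=\sum_{\mu\ne\varnothing}\widetilde K_\mu(\lambda)\,\xi_\mu/z_\mu,\qquad \xi_\mu=\prod_i\xi_{\mu_i}.\tag{1.1}$$
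Thus $\widetilde K_k=K_k$ and $\widetilde K_{k,l}=K_kK_l-K_{k,l}$. By the exponential formula, these are the $\widetilde K_\mu$ of [La].

Identify the box $(i,j)$ with its content $x=\alpha(j-1)-(i-1)$, and put
$$h_\lambda(u)=u\prod_{x\in\lambda}\frac{(u-x-\alpha)(u-x+1)}{(u-x)(u-x+\beta)}.\tag{1.2}$$
Then $G=1/h_\lambda$ is the Cauchy transform of Kerov's transition measure. The *free cumulants* $R_n=R_n(\lambda)$ are the coefficients of the compositional inverse of $G$:
$$U(a)=a^{-1}+\sum_{n\ge1}R_na^{n-1},\qquad U(G(u))=u.\tag{1.3}$$
For the function (1.2), $R_1=0$.

**Theorem A.** *For every nonempty partition $\mu$, the function $\alpha\widetilde K_\mu$ is given, for all $\lambda$ and $\alpha$, by one polynomial in*
$$\mathbb N[\alpha,\beta,R_2,R_3,\dots].$$
*Each monomial contains some $R_n$. The polynomial is homogeneous of degree $|\mu|-\ell(\mu)+2$ when $\deg\beta=1$, $\deg\alpha=2$ and $\deg R_n=n$.*

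Lassalle's free cumulants are $\alpha^{-n}R_n$, so Theorem A proves [La, Conjecture 1.2], in the homogeneous form of his tables. The proof gives a subtraction-free recursion for all the coefficients.

The following was known.

- The case $\alpha=1$ contains Kerov's conjecture. It was proved by Féray [Fe]; see also Dołęga, Féray and Śniady [DFS].
- Féray and Śniady [FS] treated the zonal case.
- For general $\alpha$, Dołęga and Féray [DF] proved that the coefficients are polynomials.
- Śniady [Sn] proved positivity of the top-degree part of $K_k$. In our notation, this consists of the monomials that do not contain $\alpha$.
- Ben Dali and Dołęga [BD] proved integrality. They also proved a different positivity conjecture of Lassalle, concerning Stanley's coordinates.

### 1.2. The Goulden–Rattan conjecture

Let $\alpha=1$, and define $C_2,C_3,\dots$ by
$$C(z)=1+\sum_{n\ge2}C_nz^n=\Big(1-\sum_{n\ge2}(n-1)R_nz^n\Big)^{-1}.$$

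**Theorem B.** *For $\alpha=1$ and every $k\ge1$, the difference $K_k-R_{k+1}$ is a polynomial in $C_2,C_3,\dots$ with nonnegative rational coefficients.*

This is [GR, Conjecture 2.4]. It strengthens Kerov's conjecture, because each $C_n$ has nonnegative coefficients in the free cumulants. Goulden and Rattan proved it for the components of weights $k-1$ and $k-3$. It was also known for the linear terms and, by Marciniak [Mar], for the coefficient of $C_2^2$.

### 1.3. Macdonald polynomials

Let $\widetilde H_\lambda[X;q,t]$ be the modified Macdonald polynomial. In this setting, identify the box $(i,j)$ with $x=q^{j-1}t^{i-1}$, and put
$$h_\lambda(u)=(u-1)\prod_{x\in\lambda}\frac{(u-qx)(u-tx)}{(u-x)(u-qtx)}.\tag{1.4}$$
Equivalently, $h_\lambda(u)=(u-1)a_\lambda(u)/a_\lambda(u/t)$, where $a_\lambda(u)$ is the eigenvalue of the operator $A_\infty(u;q,1/t)$ of [Cu].

Define $U$ and $R_n$ by (1.3), and define $s_n=s_n(\lambda)$ by
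$$\frac{1+a}{a\,U(a)}=1-\sum_{n\ge1}s_na^n.\tag{1.5}$$
If $1/h_\lambda$ is the Cauchy transform of $\mathfrak m$, then (1.5) is the $S$-transform of $x^{-1}\mathfrak m(dx)$, a measure of mass and mean $1$. Put
$$\hbar_k=(q^k-1)(1-t^k),\qquad \hbar=\hbar_1,\qquad \rho=\frac1{qt},\qquad\gamma=\rho-1,\qquad\eta=\rho\hbar .$$

**Theorem C.** *Let $k\ge1$. Expand*
$$(-1)^{k-1}\hbar_k\,k\frac{\partial}{\partial p_k}\log\widetilde H_\lambda[X+1]$$
*as a power series in the variables $\xi_j=-e_j[X]$. Each coefficient is given, for all $\lambda$, by one polynomial in $\mathbb N[\gamma,\eta,s_1,s_2,\dots]$.*

The coefficients of $\widetilde H_\lambda[X+1]$ are Macdonald analogues of the $K_\mu$. A different analogue, which involves the operator $\nabla$, appears in [BA].

### 1.4. Method and credit

Section 2 gives three identities for removing a box from $\lambda$. They come from the eigenvectors of the Nazarov–Sklyanin Lax operators [NS], whose spectral theory is due to Mickler and Moll [MM] and Mickler [Mi]. We include a short derivation in our normalization. Iterating the identities produces nested residues of the kind found in Neguț's shuffle formulas [Ne].

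The new point in Sections 3–5 is that every residue preserves the cone spanned by products of Anshelevich's free Appell polynomials [An].

Theorem B is proved in Section 6, which is independent of Sections 2–5. There we adapt Ginibre's method of duplicate variables [Gi] to formal power series.

We do not address Lassalle's finer conjectures on other expansions for general $\alpha$.

## 2. Removing a box

### 2.1. The Macdonald case

Let $\Lambda$ be the ring of symmetric functions over $\mathbb Q(q,t)$, and let $E(s)=\sum_{k\ge0} e_ks^k$. Sums over $y$ run over removable boxes.

The product (1.4) telescopes. It has simple zeros at the addable boxes $x$, and simple poles at $qty$ for the removable boxes $y$. Since $h_\lambda(0)=-1$, we can define weights $\omega_\lambda(y)$ by
$$\frac{h_\lambda(u)}u=1-\frac1u-\sum_y\frac{\omega_\lambda(y)}{u-qty}.\tag{2.1}$$

Let $\tau_w$ be the homomorphism $p_k\mapsto p_k+(-1)^{k-1}\hbar_kw^k$. For $F\in\Lambda[w]$ and $f\in\Lambda$, put
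$$\langle F\rangle=[w^0]\,E(1/w)F(w),\qquad D_0f=\langle\tau_wf\rangle .$$
We use three standard facts ([Mac, Ch. VI], in the form given in [GHT, GT]).

- **Normalization.** $\widetilde H_\lambda[1]=1$, where $X=1$ means $e_1=1$ and $e_k=0$ for $k\ge2$.
- **Eigenvalues.** $D_0\widetilde H_\lambda=d_\lambda\widetilde H_\lambda$, where the numbers $d_\lambda=1+\hbar\sum_{x\in\lambda}x$ are distinct.
- **Dual Pieri rule.** $\hbar\,\partial\widetilde H_\lambda/\partial p_1=\sum_y\omega_\lambda(y)\widetilde H_{\lambda-y}$.

For $x$ addable to $\lambda$, define $\psi_{\lambda,x}\in\Lambda[w]$ recursively by
$$\psi_{\lambda,x}=\widetilde H_\lambda+w\sum_y\frac{x\,\omega_\lambda(y)}{x-qty}\,\psi_{\lambda-y,y}.\tag{2.2}$$

**Lemma 2.1.** *We have*
$$\tau_w\widetilde H_\lambda=\widetilde H_\lambda+w\sum_y\omega_\lambda(y)\,\psi_{\lambda-y,y},\tag{2.3}$$
*and, for each removable box $y$,*
$$\widetilde H_\lambda=\sum_{k\ge0}e_{k+1}\,[w^k]\psi_{\lambda-y,y}.\tag{2.4}$$

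*Proof.* Put $\phi(s)=\frac{(1-s)(1-qts)}{(1-qs)(1-ts)}$. Then
$$\tau_wE(1/z)=\phi(w/z)E(1/z),\qquad (1-s)(\phi(s)-1)=\frac{\hbar s\,\phi(s)}{1-qts}.$$
Expanding in powers of $w/z$, define two operators on $\Lambda[w]$:
$$LF=[z^0]\frac{E(1/z)\,\phi(w/z)}{1-qtw/z}\,\tau_wF(z),$$
$$\mathcal DF=[z^0]\,E(1/z)\big\{\tau_zF(w)+(\phi(w/z)-1)\,\tau_wF(z)\big\}.$$
For $f\in\Lambda$ and $F\in\Lambda[w]$, the two identities for $\phi$ give:

1. $Lf=\tau_wf$ and $L(wF)=qt\,wLF+\tau_w\langle wF\rangle$.
2. $\mathcal Df=D_0f$ and $\mathcal D(wF)=w(\mathcal D+\hbar L)F$.
3. $\mathcal D\tau_wf=\tau_wD_0f$ and $\langle\mathcal DF\rangle=D_0\langle F\rangle$.

For the last equality, note that $E(1/z)E(1/w)\{\tau_zF(w)-\tau_wF(z)\}$ is antisymmetric in $z,w$, so its constant term is zero.

Give $w$ degree $1$. Along with the lemma, we prove the following by induction on $n$: the $\psi_{\lambda,x}$ with $|\lambda|=n$ form a basis of the degree $n$ part $\Lambda[w]_n$, and
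$$\mathcal D\psi_{\lambda,x}=d_\lambda\psi_{\lambda,x},\qquad L\psi_{\lambda,x}=x\psi_{\lambda,x}.$$
The case $n=0$ is clear. Let $|\lambda|=n\ge1$.

By induction and (2), the $d_\lambda$-eigenspace of $\mathcal D$ in $w\Lambda[w]_{n-1}$ is spanned by the vectors $w\psi_{\lambda-y,y}$. By (3), it contains $\tau_w\widetilde H_\lambda-\widetilde H_\lambda$. Comparing coefficients of $w^1$ and using the Pieri rule gives (2.3).

By (3) again, $\langle w\psi_{\lambda-y,y}\rangle$ is a multiple of $\widetilde H_\lambda$. Setting $X=1$ shows that the multiple is $1$. This is (2.4).

The equation $\mathcal D\psi_{\lambda,x}=d_\lambda\psi_{\lambda,x}$ follows from (2.2). By (1) and (2.4),
$$L\psi_{\lambda,x}=\Big(1+\sum_y\frac{x\,\omega_\lambda(y)}{x-qty}\Big)\tau_w\widetilde H_\lambda+w\sum_y\frac{qty\,x\,\omega_\lambda(y)}{x-qty}\,\psi_{\lambda-y,y}.$$
The bracket equals $x$, because $h_\lambda(x)=0$. Substituting (2.3) gives $L\psi_{\lambda,x}=x\psi_{\lambda,x}$.

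The joint eigenvalues $(d_\lambda,x)$ are distinct, so these nonzero vectors are independent. Each diagram has one more addable box than removable boxes. The number of vectors is therefore $\dim\Lambda_n+\dim\Lambda[w]_{n-1}=\dim\Lambda[w]_n$. ∎

### 2.2. The Jack case

The function (1.2) has simple zeros at the addable boxes $x$ and simple poles at $y-\beta$ for the removable boxes $y$. The zeros and poles strictly interlace. Write
$$h_\lambda(u)=u-\sum_y\frac{\omega_\lambda(y)}{u-y+\beta}.$$

In Section 2.1, put $q=e^{\alpha\varepsilon}$ and $t=e^{-\varepsilon}$, and substitute
$$p_k\mapsto\frac{1-t^{-k}}{(1-t^{-1})^k}\,p_k,\qquad w\mapsto w/\varepsilon .$$
Let $\varepsilon\to0$. Then $\widetilde H_\lambda\to J_\lambda$, by the usual Jack limit [Mac, VI.10]. The factor multiplying $p_k$ is asymptotic to $(-1)^{k-1}k\varepsilon^{1-k}$, so
$$\varepsilon^{k-1}e_k\to p_k,\qquad \varepsilon^{-1}(\tau_w-1)\to\sum_k\alpha k\,w^k\frac{\partial}{\partial p_k}.$$
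Moreover, $\varepsilon^{-1}h_\lambda(e^{\varepsilon u})$ and $\varepsilon^{-2}\omega_\lambda(y)$ tend to their Jack counterparts. Hence (2.2)–(2.4) become
$$\psi_{\lambda,x}=J_\lambda+w\sum_y\frac{\omega_\lambda(y)}{x-y+\beta}\,\psi_{\lambda-y,y},\tag{2.5}$$
$$\alpha k\,\frac{\partial J_\lambda}{\partial p_k}=\sum_y\omega_\lambda(y)\,[w^{k-1}]\psi_{\lambda-y,y},\tag{2.6}$$
$$J_\lambda=\sum_{k\ge0}p_{k+1}\,[w^k]\psi_{\lambda-y,y}\quad\text{for each removable }y.\tag{2.7}$$

## 3. A cone preserved by residues

In this section, $h=1/G$ and $U$ are any series related by (1.3). Define the free Appell polynomials $Q_n(u)$ by
$$\frac1{U(a)-u}=\sum_{n\ge0}Q_n(u)\,a^{n+1}.\tag{3.1}$$
In particular, $Q_0=1$ and $Q_1=u-R_1$.

**Lemma 3.1.**

(a) *Each product $Q_iQ_j$ is a linear combination of the $Q_n$ with coefficients in $\mathbb N[R_2,R_3,\dots]$.*

(b) *$h(u)Q_n(u)=Q_{n+1}(u)-R_{n+2}\,u^{-1}+O(u^{-2})$.*

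*Proof.* By (1.3),
$$\Gamma(a,c):=\frac{a^{-1}-c^{-1}}{U(a)-U(c)}=\Big(1-\sum_{i,j\ge1}R_{i+j}\,a^ic^j\Big)^{-1}.$$
Partial fractions give
$$\frac1{(U(a)-u)(U(c)-u)}=ac\,\Gamma(a,c)\sum_nQ_n(u)\frac{a^{n+1}-c^{n+1}}{a-c},$$
which proves (a). Setting $c=G(u)$ in the definition of $\Gamma$ gives
$$(a^{-1}-h(u))\sum_nQ_n(u)a^{n+1}=\Gamma(a,G(u)).$$
The coefficient of $a^{n+1}$ on the right is $R_{n+2}G(u)+O(G(u)^2)$, which proves (b). ∎

Let $\mathbb S$ be the following semiring:

- $\mathbb S=\mathbb N[\alpha,\beta,R_2,R_3,\dots]$ in the Jack case;
- $\mathbb S=\mathbb N[\gamma,\eta,s_1,s_2,\dots]$ in the Macdonald case.

In both cases $\mathbb S$ contains every $R_n$. In the second case this follows from (1.5).

Let $\mathcal C_m$ be the set of finite $\mathbb S$-linear combinations of products $Q_{n_1}(u_1)\cdots Q_{n_m}(u_m)$. By Lemma 3.1(a), it is closed under multiplication. It contains $\mathcal C_{m-1}$ and the variables $u_1,\dots,u_m$.

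**Lemma 3.2.** *Let $f\in\mathcal C_{m+1}$, and let $r_1,\dots,r_m\in\mathbb N$ be not all zero. Then*
$$\operatorname{Res}_v\frac{h(v)\,f(u_1,\dots,u_m,v)}{\prod_j(v-u_j)^{r_j}}\in\mathcal C_m .$$

*Proof.* We may assume $f=Q_n(v)$. The denominator has positive degree, so Lemma 3.1(b) lets us replace $h(v)Q_n(v)$ by $Q_{n+1}(v)$.

Coefficientwise in $a$,
$$\operatorname{Res}_v\frac1{(U(a)-v)\prod_j(v-u_j)^{r_j}}=\prod_j\frac1{(U(a)-u_j)^{r_j}}.$$
To see this, expand the first factor as $\sum_iv^iU(a)^{-i-1}$. By (3.1), every coefficient on the right lies in $\mathcal C_m$. ∎

An *$m$-flag* of $\lambda$ is a sequence of boxes $(y_1,\dots,y_m)$ that can be removed successively. Write $\lambda^0=\lambda$ and $\lambda^j=\lambda^{j-1}-y_j$. Let $u_j$ be the pole attached to $y_j$. Thus $u_j=y_j-\beta$ in the Jack case, and $u_j=qty_j$ in the Macdonald case.

Call a function of $(\lambda;y_1,\dots,y_m)$ **positive** if it is the evaluation of a single element of $\mathcal C_m$. The $R_n$ and $s_n$ are always those of the original diagram $\lambda$. Call a power series in $\xi_1,\xi_2,\dots$ positive if all its coefficients are positive.

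## 4. Proof of Theorem A

For a function $f$ on $(m+1)$-flags, define functions on $m$-flags by summing over the last box $y=y_{m+1}$:
$$\Sigma_0f=\sum_y\omega_{\lambda^m}(y)\,f,\qquad\Sigma f=\sum_y\frac{\omega_{\lambda^m}(y)}{y_m-y+\beta}\,f .$$
The operator $\Sigma$ is defined for $m\ge1$.

**Lemma 4.1.** *The operator $\Sigma$ preserves positivity. So does $\Sigma_0$ when $m=0$.*

*Proof.* For $m=0$, Lemma 3.1(b) gives
$$\Sigma_0Q_n(u_1)=-\operatorname{Res}_vh_\lambda(v)Q_n(v)=R_{n+2}.\tag{4.1}$$

Let $m\ge1$. By (1.2),
$$h_{\lambda^m}(v)=h_\lambda(v)\prod_{j=1}^m\zeta(v-u_j),\qquad\zeta(d)=\frac{d(d-\beta)}{(d-1)(d+\alpha)}=1+\frac\alpha{d^2-\beta d-\alpha}.$$
The box $y_m$ is addable to $\lambda^m$, so $h_{\lambda^m}$ vanishes at $v=y_m=u_m+\beta$. For a polynomial $f$, the residue theorem therefore gives
$$\Sigma f=\operatorname{Res}_v\frac{h_\lambda(v)\prod_{j=1}^m\zeta(v-u_j)}{v-u_m-\beta}\,f(u_1,\dots,u_m,v).\tag{4.2}$$

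Both $\zeta(d)$ and $1/(d-\beta)$ lie in $\mathbb N[\alpha,\beta][[d^{-1}]]$, and the second has no constant term. Expand these factors in (4.2). Only finitely many terms contribute to the residue, and Lemma 3.2 applies to each. ∎

Put $Z_\lambda=J_\lambda(1-\xi_1,-\xi_2,\dots)$, which has constant term $1$. On $m$-flags, define
$$Y_m=Z_{\lambda^m}/Z_\lambda .$$
By (2.5), the same substitution turns $[w^k]\psi_{\lambda^m,y_m}$ into $Z_\lambda\,\Sigma^kY_{m+k}$. Apply (2.7) to the diagram $\lambda^{m-1}$ and its box $y_m$. After rearranging, we obtain
$$Y_0=1,\qquad Y_m=Y_{m-1}+\sum_{k\ge1}\xi_k\,\Sigma^{k-1}Y_{m+k-1}.\tag{4.3}$$

It follows that every $Y_m$ is positive. Indeed, use induction on the total degree in $\xi$, and for fixed degree use induction on $m$. The sum in (4.3) involves only coefficients of lower degree, and $\Sigma$ preserves positivity.

Next, (2.6) says that
$$\alpha k\,\frac\partial{\partial\xi_k}(-\log Z_\lambda)=\Sigma_0\Sigma^{k-1}Y_k .$$
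By (1.1), for every partition $\nu$,
$$\alpha\widetilde K_{\nu\cup(k)}=z_\nu\,[\xi_\nu]\;\Sigma_0\Sigma^{k-1}Y_k.\tag{4.4}$$
The right side lies in $\mathbb S$ by Lemma 4.1. By (4.1), each monomial contains some $R_n$.

For homogeneity, give $u_j$ degree $1$ and $\xi_k$ degree $1-k$. Then $Q_n$ has degree $n$, the operator $\Sigma$ raises degree by $1$, and $\Sigma_0$ raises it by $2$. By (4.3), $Y_m$ has degree $0$. Formula (4.4) now gives the stated degree. ∎

**Example.** For $\nu=\varnothing$, the proof gives a closed formula, with the rightmost residue taken first:
$$\alpha K_k=-\operatorname{Res}_{u_1}\cdots\operatorname{Res}_{u_k}\frac{\prod_ih_\lambda(u_i)\prod_{i<j}\zeta(u_j-u_i)}{\prod_{i<k}(u_{i+1}-u_i-\beta)}.$$
For $k=4$, start from the function $1$ on $4$-flags. Writing each $Q_n$ in the last remaining variable,
$$\Sigma1=Q_1+\beta,\qquad\Sigma^21=Q_2+3\beta Q_1+2\alpha+2\beta^2,$$
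$$\Sigma^31=Q_3+6\beta Q_2+(5\alpha+11\beta^2)Q_1+\beta R_2+7\alpha\beta+6\beta^3 .$$
Hence
$$\alpha K_4=R_5+\beta(6R_4+R_2^2)+(5\alpha+11\beta^2)R_3+(7\alpha\beta+6\beta^3)R_2,$$
in agreement with the table in [La].

## 5. Proof of Theorem C

We now use the Macdonald weights. Define $\Sigma_0$ as before, and for $m\ge1$ put
$$\Sigma f=\sum_y\frac{y_m\,\omega_{\lambda^m}(y)}{y_m-qty}\,f,\qquad\Sigma'=\Sigma-\Sigma_0 .$$

**Lemma 5.1.** *The operators $\Sigma$ and $\Sigma'$ preserve positivity. So does $\Sigma_0$ when $m=0$.*

*Proof.* By (1.5) and (3.1), $Q_{n+1}(0)+Q_n(0)=-s_{n+1}$. For $m=0$, equation (2.1) and Lemma 3.1(b) then give
$$\Sigma_0Q_n(u_1)=-\operatorname{Res}_v\frac{h_\lambda(v)Q_n(v)}v-Q_n(0)=s_{n+1}.$$

Let $m\ge1$. By (1.4), $h_{\lambda^m}(v)=h_\lambda(v)\,\Xi(v)$, where
$$\Xi(v)=\prod_{j=1}^m\Big(1-\frac{\eta\,u_jv}{(v-u_j)(v-\rho u_j)}\Big)^{-1}.$$
The function $h_{\lambda^m}$ vanishes at $y_m=\rho u_m$ and equals $-1$ at $0$. Therefore
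$$\Sigma'f=\operatorname{Res}_v\frac{h_\lambda\,\Xi\,f}{v-\rho u_m},\qquad\Sigma f=\operatorname{Res}_v\frac{\rho u_m\,h_\lambda\,\Xi\,f}{v(v-\rho u_m)}-f|_{v=0}.$$

Expand $\Xi$ geometrically, and use
$$\frac1{v-\rho u_j}=\sum_{i\ge0}\frac{(\gamma u_j)^i}{(v-u_j)^{i+1}}.$$
Only finitely many terms contribute to each residue. Multiplication by $u_j$ or $v$ preserves $\mathcal C_{m+1}$, so Lemma 3.2 shows that $\Sigma'f$ is positive when $f$ is.

The same argument applies to the contribution of $\Xi-1$ to $\Sigma f$, because each of its terms has a factor $v$ that cancels $1/v$. For $f=Q_n(v)$, the remaining contribution is
$$\operatorname{Res}_v\,h_\lambda Q_n\Big(\frac1{v-\rho u_m}-\frac1v\Big)-Q_n(0)=\operatorname{Res}_v\frac{h_\lambda Q_n}{v-\rho u_m}+s_{n+1},$$
which is also positive. ∎

Put $Z_\lambda=\widetilde H_\lambda[X+1]$ and $Y_m=Z_{\lambda^m}/Z_\lambda$. Since $e_k[X+1]=e_k[X]+e_{k-1}[X]$, equations (2.2) and (2.4) give
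$$Y_m=Y_{m-1}+\sum_{k\ge1}\xi_k\big(\Sigma^{k-1}Y_{m+k-1}+\Sigma^kY_{m+k}\big).$$
As in Section 4, every $Y_m$ is positive.

It remains to express $\delta_k=(-1)^{k-1}k\,\partial/\partial p_k$ through flags. Note that $\tau_w=\exp\big(\sum_k\hbar_k\delta_kw^k/k\big)$.

Let $\mathbf H$ be the function on nonempty flags with value $\widetilde H_{\lambda^m}$ at an $m$-flag. Equations (2.2) and (2.3), applied to $\lambda$ and to $\lambda^m$, give
$$\tau_w\widetilde H_\lambda=\widetilde H_\lambda+w\Sigma_0(1-w\Sigma)^{-1}\mathbf H,\qquad\tau_w\mathbf H=(1-w\Sigma')(1-w\Sigma)^{-1}\mathbf H .$$
The operator $\tau_w$ acts on values, so it commutes with $\Sigma$, $\Sigma'$ and $\Sigma_0$. The second equation therefore implies
$$\tau_w^{-1}\mathbf H=(1-w\Sigma)(1-w\Sigma')^{-1}\mathbf H .$$
Differentiate the first equation in $w$ and apply $\tau_w^{-1}$:
$$\sum_k\hbar_kw^{k-1}\delta_k\widetilde H_\lambda=\Sigma_0(1-w\Sigma)^{-2}\tau_w^{-1}\mathbf H=\Sigma_0(1-w\Sigma)^{-1}(1-w\Sigma')^{-1}\mathbf H .$$
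Now substitute $X+1$ for $X$ and divide by $Z_\lambda$:
$$\hbar_k\,\delta_k\log Z_\lambda=\sum_{i+j=k-1}\Sigma_0\,\Sigma^i(\Sigma')^j\,Y_k .$$
The right side is positive by Lemma 5.1. ∎

## 6. Proof of Theorem B

Let $\alpha=1$. The only result we quote is Frobenius' formula, in the form given by Biane [Bi]:
$$K_k=-\frac1k\operatorname{Res}_u\frac1{G(u)G(u-1)\cdots G(u-k+1)}.\tag{6.1}$$

Treat $C_2,C_3,\dots$ as indeterminates, and adjoin one more indeterminate $\epsilon$. Put
$$\mathbb K=\mathbb R[\epsilon,C_2,C_3,\dots],\qquad\mathbb K_+=\mathbb R_{\ge0}[\epsilon,C_2,C_3,\dots],\qquad V(a)=a^2C(a).$$
Differentiating (1.3) gives $G'=-V(G)$. We write $V[a,c]$, $V[z,a,c]$, and so on, for the divided differences of $V$.

### 6.1. A functional

Let $G_j=G(u-j\epsilon)$. Put $T_k=(G_0G_1\cdots G_{k-1})^{-1}$ for $k\ge0$, and $T_k=G_{-1}G_{-2}\cdots G_k$ for $k<0$. Then, for all $k\in\mathbb Z$,
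$$T_{k-1}(u)=T_k\,G_{k-1},\qquad T_{k-1}(u-\epsilon)=T_k\,G_0 .\tag{6.2}$$

For $f\in\mathbb K[[z,a,c]]$, define
$$I[f]=\sum_{k\in\mathbb Z}z^{k+1}\operatorname{Res}_u\,T_k\,f(z,G_0,G_{k-1}).$$
Since $T_k=u^k(1+O(u^{-1}))$, we have $I[a^ic^j]=z^{i+j}(1+O(z))$. Thus $I$ is a continuous $\mathbb K[[z]]$-linear map to $\mathbb K[[z]]$.

By (6.1),
$$\frac1{C(z)}-I[1]\Big|_{\epsilon=1}=\sum_{k\ge1}k\,(K_k-R_{k+1})\,z^{k+1}.\tag{6.3}$$
Rationality of the coefficients is clear. It therefore suffices to prove that $1/C(z)-I[1]\in\mathbb K_+[[z]]$.

Introduce the commuting operators
$$D_a=V(a)\partial_a,\qquad D_c=V(c)\partial_c,\qquad A=e^{-\epsilon D_a},\qquad B=e^{\epsilon D_c}.$$
The *order* of a series is its lowest total degree in $z,a,c$. The derivations $D_a$ and $D_c$ raise the order, so $A^r$ and $B^r$ are well-defined ring automorphisms for real $r$.

Since $G'=-V(G)$, the operator $A$ replaces an argument $a=G_j$ by $G_{j-1}$, and $B$ replaces $c=G_j$ by $G_{j+1}$. Residues are invariant under translation of $u$, so (6.2) gives
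$$I[af]=z\,I[Af],\qquad I[cf]=z\,I[Bf].\tag{6.4}$$

Let $*$ be the involution that exchanges $a$ and $c$ and sends $\epsilon$ to $-\epsilon$. Translating $u$ by $(k-1)\epsilon$ in the $k$-th term shows that $I[f]^*=I[f^*]$.

For $i,j\in\{0,1\}$, define
$$N_{ij}=I[V(a)^iV(c)^j],\qquad E_{ij}[f]=I[V(a)^iV(c)^jf]/N_{ij}.$$
Here $N_{ij}=z^{2i+2j}(1+O(z))$ is invertible in $\mathbb K((z))$. We have
$$N_{00}^*=N_{00},\qquad N_{11}^*=N_{11},\qquad N_{01}^*=N_{10},\qquad N_{00}N_{11}=N_{10}N_{01}.\tag{6.5}$$

Only the last identity needs proof. On series $f(z,a)$, consider the functional
$$J[f]=N_{00}\,I[fV(c)]-N_{01}\,I[f].$$
It satisfies $J[1]=0$ and, by (6.4), $J[(a-z)f]=J[z(A-1)f]$. These rules let us replace any argument of $J$ by one of higher order without changing its value. So $J=0$ by continuity. Now take $f=V(a)$.

### 6.2. Duplicate variables

Change coordinates by
$$a=z+\sigma-\delta,\qquad c=z+\sigma+\delta,$$
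and let $\mathcal P=\mathbb K_+[[z,\sigma,\delta]]$. Put
$$A_i=V(a)^{-i}A\,V(a)^i=e^{-\epsilon(D_a+iV'(a))},\qquad B_j=V(c)^{-j}B\,V(c)^j=e^{\epsilon(D_c+jV'(c))}.$$

**Lemma 6.1.** *Let $(i,j)$ be $(0,0)$, $(0,1)$ or $(1,1)$, and let $r,s\ge0$.*

(a) *The operators $\partial_c$, $B_j^r$ and $A_i^sB_j^r+A_i^rB_j^s$ preserve $\mathcal P$.*

(b) *The functional $E_{ij}$ maps $\mathcal P$ into $\mathbb K_+[[z]]$.*

(c) *The series $V[z,c]$, $V[a,c]$, $V[a,a,c,c]$ and $V[z,a,a,c,c]$ lie in $\mathcal P$.*

*Proof.* (a) If $g$ is a power series with coefficients in $\mathbb K_+$, then $g(c)$ and $g(c)\pm g(a)$ lie in $\mathcal P$. Also $\partial_c=\frac12(\partial_\sigma+\partial_\delta)$, and
$$D_c\pm D_a=\tfrac12\big(V(c)\pm V(a)\big)\partial_\sigma+\tfrac12\big(V(c)\mp V(a)\big)\partial_\delta .$$
Hence the commuting, order-raising operators
$$X=\tfrac\epsilon2\big(D_c-D_a+jV'(c)-iV'(a)\big),\qquad Y=\tfrac\epsilon2\big(D_c+D_a+jV'(c)+iV'(a)\big)$$
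preserve $\mathcal P$. We have $A_i=e^{X-Y}$ and $B_j=e^{X+Y}$, and therefore
$$A_i^sB_j^r+A_i^rB_j^s=2e^{(r+s)X}\cosh\big((r-s)Y\big).$$
This proves (a).

(b) By (6.4),
$$E_{ij}[\sigma f]=E_{ij}\big[z(e^X\cosh Y-1)f\big],\qquad E_{ij}[\delta f]=E_{ij}\big[z(e^X\sinh Y)f\big].$$
Write $f\in\mathcal P$ as $f_0(z)+\sigma f_1+\delta f_2$, with $f_0,f_1,f_2\in\mathcal P$. Then $E_{ij}[f]=f_0+E_{ij}[\tilde f]$, where $\tilde f\in\mathcal P$ has higher order than $f$. Iterate and use continuity.

(c) A divided difference of a monomial is a complete homogeneous symmetric polynomial in the nodes. The generating series of these polynomials, in a variable $x$, is a product of factors of three kinds:
$$\frac1{1-xz},\qquad\frac1{1-xc},\qquad\frac1{(1-xa)(1-xc)}=\sum_{n\ge0}\frac{(x\delta)^{2n}}{(1-x(z+\sigma))^{2n+2}}.$$
Each has all its coefficients in $\mathcal P$. ∎

### 6.3. Three identities

Define, integrating coefficientwise,
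$$\ell_1=\int_0^1A^{1-r}B^r\,V[a,c]\,dr,\qquad\ell_2=\int_0^1B^r\,V[z,c]\,dr,$$
$$\Psi=z\iint_{0\le r,s\le1}A^sB^r\,V[z,a,c]\,dr\,ds+\iint_{r,s\ge0,\ r+s\le1}A^sB^r\,V[a,c]\,dr\,ds .$$

**Lemma 6.2.** *We have*
$$N_{01}-z^2=\epsilon z\,I[D_c\ell_1],\tag{6.6}$$
$$N_{01}-V(z)N_{00}=\epsilon z\,I[D_c\ell_2],\tag{6.7}$$
$$z^2-V(z)N_{00}=\epsilon^2z\,I[D_aD_c\Psi].\tag{6.8}$$

*Proof of (6.6).* Let $g_r=A^{1-r}B^r(c-a)$. Since $(D_a+D_c)(c-a)=(c-a)V[a,c]$, we have
$$\partial_rg_r=\epsilon\,g_r\cdot A^{1-r}B^rV[a,c].$$
Hence $Bc-a=e^{\epsilon\ell_1}(c-Aa)$. Taking the logarithmic derivative with respect to $D_c$ gives
$$\epsilon D_c\ell_1=\frac{V(Bc)}{Bc-a}-\frac{V(c)}{c-Aa}.$$

For $k\ne1$, the coefficient of $z^{k+1}$ on the right of (6.6) is therefore
$$\operatorname{Res}_u\,T_{k-1}\Big(\frac{V(G_{k-1})}{G_{k-1}-G_0}-\frac{V(G_{k-2})}{G_{k-2}-G_{-1}}\Big).$$
Both denominators have leading term $(k-1)\epsilon u^{-2}$, so they are invertible once $\epsilon$ is inverted. Replace $u$ by $u-\epsilon$ in the second term and use (6.2). The result is
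$$\operatorname{Res}_u\,T_k\,(G_{k-1}-G_0)\frac{V(G_{k-1})}{G_{k-1}-G_0}=\operatorname{Res}_uT_kV(G_{k-1})=[z^{k+1}]N_{01}.$$

For $k=1$, the coefficient of $z^2$ vanishes on both sides of (6.6). This is because $N_{01}=z^2+O(z^3)$ and $zD_c\ell_1$ has order at least $3$.

*Proof of (6.7).* By (6.4), the left side is
$$I\big[(c-z)V[z,c]\big]=z\,I\big[(B-1)V[z,c]\big].$$
Now use $B-1=\epsilon D_c\int_0^1B^r\,dr$.

*Proof of (6.8).* Subtracting (6.6) from (6.7) shows that the left side is $\epsilon z\,I[D_c(\ell_2-\ell_1)]$. Here
$$\ell_2-\ell_1=\int_0^1B^r\Big((z-a)V[z,a,c]+(1-A^{1-r})V[a,c]\Big)dr .$$
The factor $z-a$ commutes with $B$ and $D_c$. By (6.4), it can be replaced inside $I$ by the operator $z(1-A)$. Finally, use $1-A^\theta=\epsilon D_a\int_0^\theta A^s\,ds$ for $\theta=1$ and $\theta=1-r$. ∎

### 6.4. Conclusion

By Lemma 6.1, $\ell_2\in\mathcal P$. Symmetrizing under $r\mapsto1-r$ shows that $\ell_1\in\mathcal P$ as well. Hence
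$$P_n:=\epsilon z\,E_{01}[\partial_c\ell_n]\in z\,\mathbb K_+[[z]]\qquad(n=1,2).$$

Identities (6.6) and (6.7) read
$$N_{01}(1-P_1)=z^2,\qquad N_{01}(1-P_2)=V(z)N_{00}.$$
Together with (6.5), they give
$$W:=\frac{N_{11}}{z^2V(z)}=\frac{N_{01}}{z^2}\cdot\frac{N_{10}}{V(z)N_{00}}=\frac1{(1-P_1)(1-P_2^*)}.$$

The series $W$ is even in $\epsilon$, because $N_{11}^*=N_{11}$. So $\log W$ equals its own even part. Since $*$ does not change even parts, $\log W$ is the even part of
$$-\log(1-P_1)-\log(1-P_2)\in\mathbb K_+[[z]].$$
Therefore $W\in\mathbb K_+[[z]]$.

Next, $\partial_a\partial_c\,A^sB^r=A_1^sB_1^r\,\partial_a\partial_c$. Moreover,
$$\partial_a\partial_cV[a,c]=V[a,a,c,c],\qquad\partial_a\partial_cV[z,a,c]=V[z,a,a,c,c].$$
Both domains of integration in $\Psi$ are symmetric in $r$ and $s$. Lemma 6.1(a) and (c) thus give $\partial_a\partial_c\Psi\in\mathcal P$.

Finally, divide (6.8) by $V(z)$:
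$$\frac1{C(z)}-I[1]=\epsilon^2z^3\,W\,E_{11}[\partial_a\partial_c\Psi].\tag{6.9}$$
The right side lies in $\mathbb K_+[[z]]$ by Lemma 6.1(b). By (6.3), this proves Theorem B. ∎

**Example.** The coefficient of $\epsilon^2$ in (6.9) is $z^4V^{(4)}(z)/24+z^3V'''(z)/12$. This recovers the known leading term $\frac14\binom{k+1}3C_{k-1}$ of $K_k-R_{k+1}$; see [GR].
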